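\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\epi}{\operatorname{epi}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Critical Limit of Space-Time Discrete Threshold Dynamics:\\
Isotropic Curvature Motion with Pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the continuum limit of the thresholding algorithm on a planar grid when the mesh size $h$ and the time step $\tau$ tend to zero with $h^2/\tau^{3/2}\to\lambda\in(0,\infty)$. This scaling lies inside the regime $\tau\ll h$, which has been regarded as completely pinned. We prove that the scheme converges, for all times and through singularities, to the unique viscosity solution of a geometric motion $V=\lambda F(\kappa/\lambda)$. The grid survives in the limit, but the law is isotropic and is the same for every lattice. The function $F$ is given by a cell problem averaged over the space of lattices. It vanishes exactly on an interval $[-\kappa_*,\kappa_*]$ with $0<\kappa_*<\infty$, and $F(\kappa)/\kappa\to1$ at infinity. The limit laws therefore interpolate between motion by mean curvature and complete pinning. We also obtain the limit of the majority rule on discs, for which $\kappa_*=\pi^2/(2\zeta(3))$.
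\end{abstract}

\section{Introduction and Main Results}

This paper identifies the motion produced by the fully discrete thresholding scheme when the effect of the grid is comparable to that of curvature.

The scheme of Merriman, Bence and Osher \cite{MBO} diffuses the indicator function of a set for a time $\tau$ and then thresholds the result at $1/2$. In continuous space it converges to motion by mean curvature \cite{Evans,BG}; see \cite{IPS} for general kernels. Computations take place on a grid of some mesh size $h$, and there the interface can get stuck.

Misiats and Yip \cite{MY} studied this competition on $h\Z^2$ with $h=C\tau^\gamma$. For $\gamma>1$ they proved convergence to motion by mean curvature. For $\gamma=1$ they computed the displacement in one step at a boundary point with rational normal, and found a quantized, anisotropic velocity with pinning. For $\gamma<1$ this displacement vanishes at a point whose normal is a coordinate direction, and they describe the regime as completely pinned. The condition $h\ll\tau$ has since served as the benchmark for thresholding on graphs \cite{LL}. Other works replace the grid by a random sample \cite{LU}, or avoid pinning by a redistancing step \cite{CDM}. Pinning for minimizing movements on a lattice, a different scheme, is analyzed in \cite{BGN}. We know of no earlier theorem which identifies a limit motion of the thresholding scheme on a grid in which both pinning and motion occur.

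We first describe the algorithm. Let $\Gamma\subset\R^2$ be a lattice of covolume one. We consider sequences $h=h_n\to0$ and $\tau=\tau_n\to0$, usually omit the index $n$, and put $\e=\sqrt\tau$. Let $K=K_n\geq0$ be an even function on $h\Gamma$ of one of the following two types.
\begin{description}
\item[Case (G), heat kernels.] For some constant $C_1\geq e$,
\[
K(y)\leq C_1e^{-|y|/\e}\qquad\text{and}\qquad \sup_{y\in h\Gamma}\big|K(y)-e^{-|y|^2/(4\tau)}\big|\to0 .
\]
In this case we put $g(t)=e^{-t^2/4}$.
\item[Case (M), majority rule.] $K=\one_{\{|y|\leq\e\}}$. In this case we put $g=\one_{[-1,1]}$ and $C_1=e$.
\end{description}
The scheme of \cite{MY}, which solves the semi-discrete heat equation on $h\Z^2$, belongs to Case (G) by Lemma \ref{kernel} below. For $A\subset\R^2$ let
\[
\Psi(A)=\sum_{y\in h\Gamma}K(y)\big(\one_A(y)-\tfrac12\big).
\]
The thresholding scheme, with ties broken in any way, produces sets $E_k$ with
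\begin{equation}\label{scheme}
\{x:\Psi(E_k-x)>0\}\subset E_{k+1}\subset\{x:\Psi(E_k-x)\geq0\}.
\end{equation}
The cosets of $h\Gamma$ evolve independently, so we may let $x$ range over $\R^2$. The level set form of \eqref{scheme} takes $u_{k+1}(x)$ to be any weighted median of the values $u_k(x+y)$:
\begin{equation}\label{median}
\Psi\big(\{u_k(x+\cdot)\geq u_{k+1}(x)\}\big)\geq0,\qquad
\Psi\big(\{u_k(x+\cdot)\leq u_{k+1}(x)\}\big)\geq0 .
\end{equation}

Near a smooth interface, the vote is decided in a layer of length $\sqrt\tau$ and thickness $\tau$. In a typical direction this layer contains about $\tau^{3/2}/h^2$ grid points, even if its thickness is far below $h$. Accordingly, we assume throughout that
\begin{equation}\label{scaling}
h^2/\tau^{3/2}\to\lambda\in(0,\infty),\qquad\text{so that } \tau\asymp h^{4/3}\ll h .
\end{equation}

\subsection{Motion by a Function of Curvature and Viscosity Solutions}

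Let $F:\R\to\R$ be odd and nondecreasing, with $|F(\kappa)|\leq C|\kappa|$. The level set equation of the motion $V=F(\kappa)$ is
\begin{equation}\label{pde}
u_t=|Du|\,F(\kappa[u]),\qquad \kappa[u]=\operatorname{div}\frac{Du}{|Du|}.
\end{equation}
We allow $F$ to have jumps, and write $F(\kappa\pm)$ for its one-sided limits. Points of zero gradient are treated as in \cite{BG}.

\begin{definition}
A bounded upper semicontinuous function $u$ on $\R^2\times[0,\infty)$ is a subsolution of \eqref{pde} if, whenever $\phi\in C^2$ and $u-\phi$ has a local maximum at a point with $t>0$, we have at that point
\[
\phi_t\leq|D\phi|\,F(\kappa[\phi]+)\ \text{ if }D\phi\neq0,\qquad
\phi_t\leq0\ \text{ if }D\phi=0\text{ and }D^2\phi=0 .
\]
A function $u$ is a supersolution if $-u$ is a subsolution, and a solution if it is both.
\end{definition}

\subsection{Main Result: the Limiting Motion}

The velocity is defined by a one-dimensional cell problem. For $A\subset\R^2$ put
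\[
s_A(y)=\tfrac12\big(\one_A(y)+\one_A(-y)-1\big).
\]
This quantity increases with $A$, and it is negative exactly when both $y$ and $-y$ lie outside $A$. Since $K$ is even, $\Psi(A)=\sum K s_A$. For a lattice $\Lambda\subset\R^2$ and a continuous function $w:\R\to\R$ of at most quadratic growth, let $\epi w=\{y_2\geq w(y_1)\}$ and
\[
\Phi_\Lambda(w)=\sum_{y\in\Lambda}g(y_1)\,s_{\epi w}(y).
\]
The sum converges absolutely, because its terms vanish for $|y_2|>\max|w(\pm y_1)|$.

\begin{definition}
Let $c\geq0$ and $S>0$. A $(c,S)$-profile for $\Lambda$ is an $S$-Lipschitz function $v(x)\geq S|x|$ which equals $S|x|$ outside a bounded interval and satisfies
\begin{equation}\label{profile}
\Phi_\Lambda\big(v(x+\cdot)-v(x)-c\big)\geq0\qquad\text{for all }x\in\R .
\end{equation}
Its width is the length of the smallest interval $[x_-,x_+]\ni0$ outside which $v=S|x|$. The infimum of the widths is denoted by $\ell_{c,S}(\Lambda)$.
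\end{definition}

A profile is a piece of interface which turns from slope $-S$ to slope $S$ and retreats by at most $c$ in one step. Let $\mu_\lambda$ be the $SL_2(\R)$-invariant probability measure on the lattices of covolume $\lambda$. Define
\begin{equation}\label{law}
\rho_\lambda(c)=\sup_{S>0}\frac1{2S}\int\ell_{c,S}\,d\mu_\lambda,\qquad
F_\lambda(\kappa)=\sup\{c>0:\kappa\rho_\lambda(c)>1\}\quad(\kappa\geq0),
\end{equation}
with $\sup\emptyset=0$, and extend $F_\lambda$ as an odd function. The function $\rho_\lambda$ is nonincreasing. It will turn out to be the least radius of curvature compatible with the speed $c$.

\begin{thm}[Convergence in the critical case]\label{T1}
Assume \eqref{scaling}, in Case (G) or (M). Let $u_0$ be continuous, and constant outside a closed disc. Among functions which keep this constant value outside the disc, equation \eqref{pde} with $F=F_\lambda$ has a unique solution $u$ with $u(\cdot,0)=u_0$. For every choice of the medians in \eqref{median} and every $T>0$,
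\[
u_{\lfloor t/\tau\rfloor}(x)\to u(x,t)\qquad\text{uniformly on }\R^2\times[0,T].
\]
\end{thm}

We record two consequences.
\begin{enumerate}
\item The theorem describes the sets \eqref{scheme}. Suppose that for each $\beta>0$ we have $\{u_0>\beta\}\subset E_0\subset\{u_0\geq-\beta\}$ on the grid for large $n$. Let $u_k^-$ and $u_k^+$ be obtained with the smallest and the largest medians. By induction, $\{u_k^->\beta\}\subset E_k\subset\{u_k^+\geq-\beta\}$ on the grid. Hence $\one_{E_{\lfloor t/\tau\rfloor}}$ tends to $1$ locally uniformly in $\{u>0\}$, and to $0$ locally uniformly in $\{u<0\}$.
\item The law depends only on $\lambda$ and $g$. It does not depend on the normal direction, on the lattice $\Gamma$, or on how the heat kernel is discretized.
\end{enumerate}

\subsection{Main Results: Pinning and Depinning}

Let $m=\int t^2g\,dt\big/\big(2\int g\,dt\big)$. Thus $m=1$ in Case (G) and $m=1/6$ in Case (M).

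\begin{thm}[The velocity function]\label{T2}
The function $F_\lambda$ is odd and nondecreasing, and has the following properties.
\begin{enumerate}
\item[(i)] $F_\lambda(\kappa)=\lambda F_1(\kappa/\lambda)$ and $|F_\lambda(\kappa)|\leq C|\kappa|$.
\item[(ii)] $F_1(\kappa)/\kappa\to m$ as $\kappa\to\infty$.
\item[(iii)] There is $\kappa_*\in(0,\infty)$ such that $F_1(\kappa)=0$ if and only if $|\kappa|\leq\kappa_*$.
\end{enumerate}
\end{thm}

For fixed $\kappa$, the velocity $F_\lambda(\kappa)$ therefore tends to $m\kappa$ as $\lambda\to0$ and vanishes for large $\lambda$. The whole transition from motion by mean curvature to complete pinning takes place within the scaling \eqref{scaling}. In units of the mesh size, the critical radius of curvature is $(\e/h)^3/\kappa_*$.

\begin{thm}[Majority rule]\label{T3}
In Case (M), $\kappa_*=\pi^2/(2\zeta(3))$.
\end{thm}

Bagnoli and Mencarelli \cite{BM} measured the critical radius of the majority rule and fitted a quadratic function of the range $\e/h$ to their data. Theorems \ref{T1} and \ref{T3} show that the asymptotic law is cubic.

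Our results are planar and give no rate of convergence. We do not know whether $F_1$ is continuous, and the proofs do not need this. There is no conflict with the one-step computations of \cite{MY}, which concern a fixed rational direction. However, pinning in such directions does not imply that the interface stands still.

The proof follows the framework of \cite{BS}, with perturbed test functions \cite{EvansP} in place of pointwise consistency. After the deciding layer is rescaled to unit size, the grid becomes a lattice which equidistributes as the normal turns. This way of treating lattice points in thin regions comes from \cite{ElM,MS}. The same parabolic scaling governs grid peeling \cite{EHN,RRS}, and Calder and Smart \cite{CS} use a cell problem at this scale for the peeling of random points. Two further arguments are needed here. Lemma \ref{gain} makes \eqref{profile} strict, so that it survives a perturbation of the lattice and of the weights. Proposition \ref{upper} then assembles about $1/\e$ profiles, each for a different lattice, into one barrier by Minkowski addition.

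\section{Properties of discrete heat kernels and lattice sums}

\subsection{Decay and asymptotics.}
By \eqref{scaling}, $h/\e\to0$. The kernel of the semi-discrete heat equation at the point $(ih,jh)$ is $G_iG_j$, where
\[
G_j=\frac1{2\pi}\int_{-\pi}^{\pi}e^{\mathrm{i}j\xi}e^{\alpha(\cos\xi-1)}\,d\xi,\qquad\alpha=\frac{2\tau}{h^2};
\]
see \cite[Section 2]{MY}. Multiplying $K$ by a positive constant does not change the scheme.

\begin{lem}\label{kernel}
The weights $K(ih,jh)=G_iG_j/G_0^2$ belong to Case (G).
\end{lem}
\begin{proof}
Let $b=h/\e\leq1$ and $j\geq0$. Shift the contour to $\xi+\mathrm{i}b$. Since $\cos\xi\cosh b\leq\cos\xi+b^2$ and $\alpha b^2=2$, we get $G_j\leq e^{2-jb}G_0$. This gives the decay, with $C_1=e^4$. Next substitute $\xi=bz$. The functions $\one_{\{|z|<\pi/b\}}e^{2(\cos bz-1)/b^2}$ converge to $e^{-z^2}$ in $L^1$ by dominated convergence. Hence $2\pi G_j/b-\sqrt\pi\,e^{-(jb)^2/4}\to0$ uniformly in $j$.
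\end{proof}

In both cases $K\geq1/2$ on $\{|y|\leq\e\}$ for large $n$. As $h$ is comparable to a power of $\e$, we also have
\begin{equation}\label{tail}
\sum_{|y|\geq\delta}K(y)\to0\qquad\text{for every }\delta>0 .
\end{equation}
Finally, $\Psi(A^c)=-\Psi(A)$, so \eqref{median} gives
\begin{equation}\label{vote}
\Psi(A)>0\quad\Longrightarrow\quad \inf_Au_k(x+\cdot)\leq u_{k+1}(x)\leq\sup_Au_k(x+\cdot).
\end{equation}

\subsection{An estimate valid for every lattice.}
The next lemma controls the scheme in all directions, including those close to rational ones.

\begin{lem}\label{uniform}
For every $M\geq1$ there is $R=R(M)\geq1$, depending only on $M$ and $C_1$, with the following property. Let $N$ be a seminorm and $l$ a linear form on $\R^2$ such that $Q=\{N\leq1,\ |l|\leq1\}$ is bounded. Let $\omega$ be a function on a lattice $\Lambda$ with $\frac12\one_{\{N\leq1\}}\leq\omega\leq C_1e^{-N}$. Then
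\[
A\supset\{l\geq-1,\ N\leq R\}\cup\{l\geq MN^2\}\quad\Longrightarrow\quad\sum_{\Lambda}\omega s_A\geq\tfrac18 .
\]
In particular, the conclusion holds if $A\supset\{l\geq N^2-C_0\}$, where $C_0=R(1)^2+1$.
\end{lem}
\begin{proof}
Let $n_Q=\#(\Lambda\cap Q)\geq1$. The points of $Q$ contribute at least $n_Q/4$. For $t\geq1$ the set $tQ$ is covered by at most $(4t+1)^2\leq25t^2$ translates of $Q/2$. Each translate contains at most $n_Q$ lattice points, since their differences lie in $Q$.

If $s_A(y)<0$, then $N(y)>R$ and $|l(y)|<MN(y)^2$. Those $y$ which also satisfy $j\leq N(y)<j+1$ lie in $M(j+1)^2Q$. For an integer $R$, the negative terms thus have total size at most
\[
n_Q\sum_{j\geq R}25\,C_1M^2(j+1)^4e^{-j},
\]
and this is at most $n_Q/8$ if $R$ is large.
\end{proof}

Let $q\in\R^2$ and $b>0$, and take $N=|y|/\e$ and $l=-q\cdot y/(b\tau)$. The lemma gives $\Psi(\{q\cdot y+b|y|^2\leq C_0b\tau\})\geq1/8$. By \eqref{tail} and \eqref{vote}, for $n\geq n(\delta)$,
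\begin{equation}\label{quad}
u_k(x+y)\leq a+q\cdot y+b|y|^2\ \text{ for }|y|\leq\delta\quad\Longrightarrow\quad u_{k+1}(x)\leq a+C_0b\tau .
\end{equation}

\subsection{Rescaling and equidistribution.}
Let $e_\theta=(\cos\theta,\sin\theta)$ and $\nu_\theta=(\sin\theta,-\cos\theta)$. Put
\[
L_\theta y=\Big(\frac{y\cdot e_\theta}{\e},\,-\frac{y\cdot\nu_\theta}{\tau}\Big),\qquad
\Lambda_n(\theta)=L_\theta(h\Gamma)=\frac h{\e^{3/2}}\begin{pmatrix}\e^{1/2}&0\\0&\e^{-1/2}\end{pmatrix}O_{-\theta}\Gamma,
\]
where $O_{-\theta}$ is the rotation by $-\theta$. Let $\mathcal X$ be the locally compact space of all planar lattices. In $\mathcal X$, $\Lambda_n\to\Lambda$ means that $\Lambda_n=T_n\Lambda$ with matrices $T_n\to I$.

We use two classical facts. The first is the equidistribution of expanding circles \cite[Section 5]{MS}; see also \cite{EsM}. If $\theta$ is uniformly distributed in an interval, then the law of $\operatorname{diag}(a,a^{-1})O_{-\theta}\Gamma$ converges weakly to $\mu_1$ as $a\to0$. By \eqref{scaling}, for a compact interval $I$, $\varphi\in C(I)$ and $\xi\in C_c(\mathcal X)$,
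\begin{equation}\label{equi}
\int_I\varphi(\theta)\,\xi(\Lambda_n(\theta))\,d\theta\to\int_I\varphi\,d\theta\int\xi\,d\mu_\lambda .
\end{equation}
The second is Siegel's formula \cite{Siegel}. For Borel $f\geq0$, the $\mu_1$-mean of $\sum_{y\in\Lambda\setminus0}f(y)$ is $\int f$, and the mean of the sum over primitive vectors is $6\pi^{-2}\int f$.

Call $\Lambda$ \emph{regular} if, for every nonzero $y\in\Lambda$, $y_1\neq0$ and $g$ is continuous at $y_1$. Almost every lattice is regular. We have $|L_\theta^{-1}z|^2=\tau(z_1^2+\tau z_2^2)$. Hence, if $\Lambda_n(\theta_n)$ converges to a regular lattice, the weights $\omega_n=K\circ L_{\theta_n}^{-1}$ satisfy the hypotheses of the following lemma.

\begin{lem}\label{usc}
Let $T_n\to I$, and let $\omega_n$ be functions on $T_n\Lambda$ with $0\leq\omega_n(y)\leq C_1e^{-|y_1|}$ and $\omega_n(T_ny)\to g(y_1)$ for all $y\in\Lambda$. If the functions $w_n$ are uniformly Lipschitz and converge pointwise to $w$, then
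\[
\limsup_n\sum_{T_n\Lambda}\omega_n\,s_{\epi w_n}\leq\Phi_\Lambda(w).
\]
\end{lem}
\begin{proof}
Since $\epi w$ is closed, $\limsup s_{\epi w_n}(T_ny)\leq s_{\epi w}(y)$ for each $y$. All terms vanish outside a fixed set $\{|y_2|\leq C(1+|y_1|)\}$, and a unit square contains a bounded number of points of $T_n\Lambda$. So the tails of the sums are uniformly small.
\end{proof}

We write $\Lambda^p=\{(y_1,y_2-py_1):y\in\Lambda\}$. This shear preserves $\mu_\lambda$, and $\Phi_\Lambda(w(t)+pt)=\Phi_{\Lambda^p}(w)$.

\section{The cell problem}

\subsection{Minimal profiles.}
Consider a convex function with slope $-S$ to the left of an interval $J$ and slope $S$ to its right. After a translation of its graph, it lies above $S|x|$ and equals $S|x|$ outside an interval of length $|J|$ which contains $0$. We perform this translation without further mention.

\begin{lem}\label{minimal}
For $c>0$, every lattice has a pointwise smallest $(c,S)$-profile. Its width is $\ell_{c,S}\leq C_0S/c$. The function $\ell_{c,S}$ is lower semicontinuous on the set of regular lattices, and $\ell_{c,S}\uparrow\ell_{0,S}$ as $c\downarrow0$.
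\end{lem}
\begin{proof}
Let $\kappa=2c/C_0$, and let $v'$ increase from $-S$ to $S$ at the constant rate $\kappa$. With $p=v'(x)$ we have $v(x+t)-v(x)\leq pt+\kappa t^2/2$. Lemma \ref{uniform}, with $N=|y_1|$ and $l=2(y_2-py_1)/\kappa$, gives \eqref{profile}. The width is $C_0S/c$.

Since $\Phi_\Lambda$ is nonincreasing, the minimum of two profiles is a profile. By Lemma \ref{usc}, so is a decreasing limit of profiles. Profiles are uniformly Lipschitz, so their pointwise infimum is such a limit. It has the least width.

Finally, a sequence of profiles with bounded widths has a locally uniformly convergent subsequence, and the width does not increase in the limit. Together with Lemma \ref{usc}, this gives the last two claims.
\end{proof}

In particular, the integrals in \eqref{law} are well defined, $\rho_\lambda(c)\leq C_0/(2c)$, and $|F_\lambda(\kappa)|\leq C_0|\kappa|/2$.

\subsection{A strict inequality.}
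In Case (G), inequality \eqref{profile} might be an equality, and then an arbitrarily small change of the weights could destroy it. We show that an inf-convolution with any parabola makes it strict.

\begin{lem}\label{gain}
Let $c,\sigma>0$ and $0<\delta<1$, and let $\Lambda$ be regular. For all sufficiently large $S$, the smallest $(c,S)$-profile $v$ has the following property. For $x\in\R$ and $|p|\leq(1-\delta)S$ put
\[
w(t)=v(x+t)-v(x),\quad q(t)=pt+\frac{t^2}{2\sigma},\quad \tilde w(t)=\min_{|b|\leq2\delta S}\{w(b)+q(t-b)\}.
\]
Then $\Phi_\Lambda(\tilde w-c)>0$.
\end{lem}
\begin{proof}
We have $\tilde w\leq w$ on $[-2\delta S,2\delta S]$. In Case (M) this gives $\Phi_\Lambda(\tilde w-c)\geq0$, which suffices because $\Phi_\Lambda$ takes values in $\frac12+\Z$.

Consider Case (G). All estimates below are uniform in $x$ and $p$. Fix
\[
M=\max\{1,16/(c\delta)\},\qquad\kappa=\min\{1,c/R(M)^2\},\qquad\beta=\kappa\delta^2/256 .
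\]

\noindent\textbf{Step I. It suffices to gain one lattice point.}
Since $g$ is even,
\[
\Phi_\Lambda(\tilde w-c)-\Phi_\Lambda(w-c)=\sum_{y\in\Lambda}g(y_1)\big(\one_{\{y_2+c\geq\tilde w(y_1)\}}-\one_{\{y_2+c\geq w(y_1)\}}\big).
\]
A negative term has $|y_1|>2\delta S$ and $-S|y_1|\leq y_2+c<q(y_1)$. Hence $|y_2+c|\leq C(\delta,\sigma)y_1^2$ for such a term, and together these terms have size $O(S^2e^{-\delta^2S^2})=o(g(\delta S))$. So it is enough to find $y\in\Lambda$ with
\begin{equation}\label{point}
|y_1|\leq\delta S,\qquad\tilde w(y_1)\leq y_2+c<w(y_1).
\end{equation}
Suppose that there is no such point.

\medskip\noindent\textbf{Step II. The profile is then nearly below a line.}
We claim that
\begin{equation}\label{flat}
w(t)\leq pt+4\beta S^2\qquad\text{for }|t|\leq\delta S .
\end{equation}
Fix $B>0$. If $\Lambda^p$ has a nonzero vector of length at most $B/S$, then $\Lambda$ has a nonzero vector with $|y_1|\leq B/S$ and $|y_2|\leq2B$. For large $S$ this contradicts regularity. A lattice of fixed covolume whose shortest vector has length $a$ has covering radius $O(1/a)$. Therefore the covering radius of $\Lambda^p$ is $o(S)$.

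Let $\beta'=\beta\min\{1,\sigma\}/4$. Each of the two rectangles
\[
\{\beta'S\leq\pm z_1\leq2\beta'S,\ \ \beta\beta'S^2/2\leq z_2\leq\beta\beta'S^2\}
\]
contains a point of $\Lambda^p$ when $S$ is large. We obtain two vectors $z\in\Lambda$, one for each sign of $z_1$, with
\[
0<|z_1|\leq\beta S,\qquad q(z_1)\leq z_2\leq pz_1+\beta S|z_1| .
\]
The set $Z=\{y\in\Lambda:y_2+c\geq w(y_1)\}$ contains $0$. If $y\in Z$ and $|y_1|,|y_1+z_1|\leq\delta S$, then
\[
\tilde w(y_1+z_1)\leq w(y_1)+q(z_1)\leq y_2+z_2+c .
\]
As $y+z$ does not satisfy \eqref{point}, it belongs to $Z$. Thus $jz\in Z$ for all integers $j\geq0$ with $|jz_1|\leq\delta S$. At the points $t=jz_1$ this gives $w(t)-pt\leq c+\beta S^2$. Since $w(t)-pt$ is $2S$-Lipschitz, \eqref{flat} follows.

\medskip\noindent\textbf{Step III. A smaller profile.}
Let $\Pi(x+t)=v(x)+pt+\kappa t^2/2-1$. Define $\hat v=\min\{v,\Pi\}$ on $J=[x-\delta S/2,x+\delta S/2]$, and $\hat v=v$ elsewhere. By \eqref{flat}, $\Pi(x+t)>v(x+t)$ for $\delta S/4\leq|t|\leq\delta S/2$. Also $|\Pi'|\leq S$ on $J$. So $\hat v$ is $S$-Lipschitz.

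Apply \eqref{flat} at $\pm\delta S$ and use $v\geq S|\cdot|$. For $|t|\leq\delta S/2$ we get
\[
v(x)+pt\mp S(x+t)\geq(S\mp p)(\delta S\mp t)-4\beta S^2\geq\tfrac12\delta^2S^2-4\beta S^2>1 .
\]
Thus $S|\cdot|\leq\hat v\leq v$.

Where $\hat v=v$, inequality \eqref{profile} holds for $\hat v$ by monotonicity. At any other point $x'$ we have $|x'-x|<\delta S/4$. Let $p'=\Pi'(x')$. Then $\hat v(x'+t)-\hat v(x')-p't$ is at most $\kappa t^2/2$ for $|t|\leq\delta S/4$, and at most $2S|t|\leq8t^2/\delta$ otherwise. Lemma \ref{uniform}, with $N=|y_1|$ and $l=2(y_2-p'y_1)/c$, gives \eqref{profile} at $x'$. So $\hat v$ is a profile with $\hat v(x)=v(x)-1$. This contradicts minimality.
\end{proof}

\section{Sets which move with a given speed}

We write $B_r(x)$ for open discs and $\bar B_r(x)$ for closed discs, and omit the center if it is $0$. The two propositions of this section connect $\rho_\lambda$ with the scheme. Both remain valid along subsequences.

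\subsection{The lower bound for the radius.}

\begin{prop}\label{lower}
Let $c,\beta>0$ and $|x_0|=r>0$. Let $A_n\subset\bar B_{r+o(1)}$ be compact sets with $\dist(x_0,A_n)\to0$, such that
\begin{equation}\label{stable}
\Psi(A_n+\bar B_{c\tau}-x)\geq-o(1)\qquad\text{uniformly for }x\in A_n\cap B_\beta(x_0).
\end{equation}
Then $r\geq\rho_\lambda(c)$.
\end{prop}
\begin{proof}
Write $x_0=r\nu_{\theta_0}$, and let $H_n(\theta)=\max_{a\in A_n}a\cdot\nu_\theta$. The distribution $\Sigma_n=H_n''+H_n$ is the length measure of the boundary of the convex hull of $A_n$, parametrized by the normal angle. Along a subsequence, $H_n\to H$ uniformly and $\Sigma_n\rightharpoonup\Sigma=H''+H$. We have $H\leq r=H(\theta_0)$. Choose a small compact interval $I$ centered at $\theta_0$. For large $n$ and $\theta$ in a neighborhood of $I$, the maximum defining $H_n(\theta)$ is then attained only in $B_{\beta/2}(x_0)$.

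Fix $S$. Put $\alpha=\arctan(\e S)$ and $f_n(\theta)=\e^{-1}\Sigma_n([\theta-\alpha,\theta+\alpha])$.

\medskip\noindent\textbf{Step I.} \emph{If $\theta_n\in I$ and $\Lambda_n(\theta_n)$ converges along a subsequence to a regular lattice $\Lambda$, then $\liminf f_n(\theta_n)\geq\ell_{c,S}(\Lambda)$ along it.}

We may assume that $f_n(\theta_n)$ has a finite limit. Let $o_n$ be the intersection of the support lines of $A_n$ with normals $\nu_{\theta_n\pm\alpha}$, and let $A_n'=L_{\theta_n}(A_n-o_n)$. This set lies in the cone $\{z_2\geq S|z_1|\}$. It touches the two sides at points $(x_n^\pm,S|x_n^\pm|)$, with $x_n^-\leq0\leq x_n^+$ and $x_n^+-x_n^-\leq f_n(\theta_n)$. The function
\[
v_n(x)=\min_{a\in A_n'}\{a_2+S|x-a_1|\}
\]
is $S$-Lipschitz, lies above $S|x|$, and equals $S|x|$ outside $[x_n^-,x_n^+]$. Pass to a subsequence with $v_n\to v$.

Fix $x$, and let $a$ be a minimizer for $v_n(x)$. It stays bounded, because $S|a_1|\leq a_2\leq v_n(x)$. The corresponding point of $A_n$ is thus within $O(\e)$ of a support point, and \eqref{stable} applies to it. For $a'\in A_n'$ we have $v_n(x+a_1'-a_1)\leq v_n(x)+a_2'-a_2$. Moreover $L_{\theta_n}\bar B_{c\tau}\subset[-c\e,c\e]\times[-c,c]$. Therefore
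\[
A_n'+L_{\theta_n}\bar B_{c\tau}-a\subset\epi\big(v_n(x+\cdot)-v_n(x)-c-Sc\e\big).
\]
By \eqref{stable} and Lemma \ref{usc}, $v$ satisfies \eqref{profile}. So $v$ is a profile of width at most $\lim f_n(\theta_n)$.

\medskip\noindent\textbf{Step II.} Let $\underline f(\Lambda)$ be the supremum, over all $n_0$ and all neighborhoods $U$ of $\Lambda$, of
\[
\inf\{f_n(\theta):n\geq n_0,\ \theta\in I,\ \Lambda_n(\theta)\in U\}.
\]
This function is lower semicontinuous. By Step I, $\underline f\geq\ell_{c,S}$ almost everywhere. If $\xi\in C_c(\mathcal X)$ and $0\leq\xi\leq\underline f$, a finite cover of the support of $\xi$ shows that $f_n\geq\xi\circ\Lambda_n-o(1)$ uniformly on $I$. Apply \eqref{equi} and let $\xi\uparrow\underline f$. For every continuous $\varphi\geq0$ supported in $I$,
\[
2S\int\varphi\,d\Sigma=\lim_n\int\varphi f_n\,d\theta\geq\int\varphi\,d\theta\int\ell_{c,S}\,d\mu_\lambda .
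\]
Hence $H''\geq\frac1{2S}\int\ell_{c,S}\,d\mu_\lambda-r$ near $\theta_0$. Since $H$ has a maximum at $\theta_0$, the right hand side cannot be positive. This holds for every $S$.
\end{proof}

\subsection{The matching upper bound.}

\begin{prop}\label{upper}
Let $0<c<c'$ and $\rho_\lambda(c)<r'<r=|x_0|$. There are compact sets $D_n\to\bar B_{r'}$, in the Hausdorff distance, such that $d_n=\dist(\cdot,D_n)$ satisfies
\[
\liminf_n\Psi\big(\{y:d_n(x_n+y)\leq d_n(x_n)+c'\tau\}\big)>0\qquad\text{whenever }x_n\to x_0 .
\]
\end{prop}
\begin{proof}
Fix $0<\sigma<r-r'$, and $\delta\in(0,1)$ with $\rho_\lambda(c)+3\delta<(1-\delta)r'$. Put
\[
R=R\big(\max\{1,1/(\sigma c')\}\big),\qquad r_0=R^2/c'.
\]
The number $S\geq2R/r_0$ will be chosen in Step III. We write $S'=(1-\delta)S$.

Call a compact set $P$ an \emph{$\eta$-patch for $\theta$} if, for all $a\in P$ and all $\nu=\nu_{\theta+\alpha}$ with $|\alpha|\leq\e S'$,
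\begin{equation}\label{patch}
(P-a)\cap B_\sigma(\sigma\nu)=\emptyset\quad\Longrightarrow\quad\Psi\big(P-a+\bar B_{\sigma+c'\tau}(-\sigma\nu)\big)\geq\eta .
\end{equation}
This property is invariant under translations of $P$. Each patch below lies within Hausdorff distance $O(\tau)$ of a segment parallel to $e_\theta$, which we call its \emph{axis}.

\medskip\noindent\textbf{Step I. A patch for every direction.}
Let $P$ be the convex hull of the arc $\{r_0\nu_{\theta+\alpha}:|\alpha|\leq2\e S\}$. It has an axis of length $4r_0S\e$. We claim that for large $n$ it is a $\frac18$-patch, for every $\theta$.

By convexity, the hypothesis in \eqref{patch} forces $a=r_0\nu$. Let $A$ be the set in the conclusion. It contains $\bar B_\sigma(-\sigma\nu)=\{-y\cdot\nu\geq|y|^2/(2\sigma)\}$. Suppose that $|y|\leq R\e$ and $y\cdot\nu\leq c'\tau/2$. The vector $y^*=y+(r_0+\sigma)\nu$ makes an angle of at most $2R\e/r_0\leq\e S$ with $\nu$, and
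\[
r_0<|y^*|\leq r_0+\sigma+y\cdot\nu+\frac{|y|^2}{2r_0}\leq r_0+\sigma+c'\tau .
\]
So $y^*$ is within $\sigma+c'\tau$ of the arc, which means that $y\in A$. Now apply Lemma \ref{uniform} with $N=|y|/\e$ and $l=-2y\cdot\nu/(c'\tau)$.

\medskip\noindent\textbf{Step II. Nearly optimal patches.}
Let $\Lambda$ be regular, and let $S$ be so large that Lemma \ref{gain} applies. Let $v$ be the smallest profile, and let $W$ be its graph over $J=[x_--2\delta S,x_++2\delta S]$. The set $L_\theta^{-1}W$ has an axis of length $(\ell_{c,S}(\Lambda)+4\delta S)\e$. We claim that there are $\eta>0$ and a neighborhood $U$ of $\Lambda$ such that, for large $n$, it is an $\eta$-patch for every $\theta$ with $\Lambda_n(\theta)\in U$.

Suppose not. Along a subsequence we find $\theta_n$ with $\Lambda_n(\theta_n)\to\Lambda$, directions $\nu_n=\nu_{\theta_n+\e p_n}$ with $p_n\to p\in[-S',S']$, and points $a_n$ with $L_{\theta_n}a_n\to(x,v(x))$. For these, the hypothesis of \eqref{patch} holds, while the sets $A_n$ in its conclusion satisfy $\limsup\Psi(A_n)\leq0$. For $y=L_{\theta_n}^{-1}z$ with $z$ bounded,
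\begin{equation}\label{expand}
y\cdot\nu_n=\tau(pz_1-z_2+o(1)),\qquad|y|^2=\tau(z_1^2+o(1)).
\end{equation}
In the limit the hypothesis becomes $v(x+b)-v(x)\geq pb-b^2/(2\sigma)$ for $x+b\in J$. Since $|p|<S$, this forces $x\in[x_-,x_+]$. Thus $x+b\in J$ for all $|b|\leq2\delta S$.

The disc $\bar B_{\sigma+c'\tau}(-\sigma\nu_n)$ contains $\{y\cdot\nu_n+|y|^2/(2\sigma)\leq c'\tau\}$. Let $\tilde w$ be as in Lemma \ref{gain}. By \eqref{expand} and $c<c'$, every point of $\epi(\tilde w-c)$ has a neighborhood which lies in $L_{\theta_n}A_n$ for large $n$.

Next we control the negative terms of $\Psi(A_n)=\sum Ks_{A_n}$. They satisfy $|y\cdot\nu_n|<|y|^2/(2\sigma)$. If also $|y|\leq j\e$ with $j\geq1$, then $L_{\theta_n}y\in[-j,j]\times[-Cj^2,Cj^2]$. This box contains $O(j^3)$ points of $\Lambda_n(\theta_n)$, uniformly in $n$. So the negative terms with $|y|>j_0\e$ have total size $O(\sum_{j\geq j_0}j^3e^{-j})$, and the others lie in a fixed box after rescaling. Fatou's lemma therefore applies and gives
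\[
\liminf\Psi(A_n)\geq\Phi_\Lambda(\tilde w-c)>0,
\]
a contradiction.

\medskip\noindent\textbf{Step III. Choice of the patches.}
For $\Lambda\in\mathcal X$, let $b_S(\Lambda)$ be the infimum of the numbers $b$ with the following property. There are a neighborhood $U$ of $\Lambda$ and constants $\eta,C,n_0>0$ such that, for $n\geq n_0$, each $\theta$ with $\Lambda_n(\theta)\in U$ has an $\eta$-patch within distance $C\tau$ of an axis of length at most $b\e$.

The function $b_S$ is upper semicontinuous by definition. By Step I, $b_S\leq4r_0S$. By Step II, $\limsup_{S\to\infty}(b_S-\ell_{c,S})/(2S)\leq2\delta$ almost everywhere. By Fatou's lemma we can fix $S$ with
\[
\int b_S\,d\mu_\lambda\leq2S(\rho_\lambda(c)+3\delta)<2S'r' .
\]
Approximate $4r_0S-b_S$ from below by nonnegative functions in $C_c(\mathcal X)$. This yields a continuous function $f>b_S$ with $\int f\,d\mu_\lambda<2S'r'$, which equals a constant larger than $4r_0S$ outside a compact set. Cover that compact set by finitely many of the neighborhoods $U$, and use Step I outside it. We obtain $\eta,C>0$ such that, for large $n$, \emph{every} $\theta$ has an $\eta$-patch within distance $C\tau$ of an axis of length at most $\e f(\Lambda_n(\theta))$.

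\medskip\noindent\textbf{Step IV. Minkowski addition.}
Let $I$ be an interval. For $t\in[0,2\e S')$, consider the angles $\theta\in t+2\e S'\Z$ within distance $\e S'$ of $I$. Their closed $\e S'$-neighborhoods cover $I$. By \eqref{equi}, the average over $t$ of $\sum_\theta\e f(\Lambda_n(\theta))$ converges to
\[
\frac{|I|}{2S'}\int f\,d\mu_\lambda<r'|I| .
\]
For large $n$ we can therefore choose $t$ so that the axes of the corresponding patches have total length less than $r'|I|$. Add one segment parallel to some $e_\theta$, $\theta\in I$, to make the total exactly $r'|I|$.

Write $x_0=r\nu_{\theta_0}$. Divide $[\theta_0-\pi/2,\theta_0+\pi/2]$ into equal intervals, whose number tends to infinity sufficiently slowly, and do this in each of them. Translate the patches and segments so that the axes and segments are centered at $0$. Let $D_n$ be the Minkowski sum of all of them. There are $O(1/\e)$ summands, so $D_n$ is within $O(\e)$ of the sum of the axes and segments. The latter is convex, and its support function at a unit vector $\nu$ converges to
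\[
\frac{r'}2\int_{\theta_0-\pi/2}^{\theta_0+\pi/2}|e_\theta\cdot\nu|\,d\theta=r' .
\]
Hence $D_n\to\bar B_{r'}$.

Let $x_n\to x_0$, and write $x_n=z+d\nu$, where $z$ is a nearest point of $D_n$ and $d=d_n(x_n)$. Then $d\to r-r'>\sigma$ and $\nu\to\nu_{\theta_0}$. So one of the summands $P$ is a patch for an angle within $\e S'$ of the angle of $\nu$. Write $z$ as a sum of points of the summands, and let $a$ be the point taken from $P$. Then $P-a\subset D_n-z$, and this set does not meet $B_d(d\nu)\supset B_\sigma(\sigma\nu)$. Thus \eqref{patch} applies. Finally, if $y=b+y'$ with $b\in P-a$ and $|y'+\sigma\nu|\leq\sigma+c'\tau$, then
\[
d_n(x_n+y)\leq|x_n+y-(z+b)|=|d\nu+y'|\leq d+c'\tau .
\]
So the set in the statement has $\Psi\geq\eta$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

In this section $F=F_\lambda$ and $\rho=\rho_\lambda$. By Lemma \ref{minimal}, $F(0\pm)=0$.

\subsection{The comparison principle.}
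The usual proof \cite{CIL} needs one additional observation to deal with the jumps of $F$.

\begin{prop}\label{comparison}
Let $u$ be a subsolution and $v$ a supersolution of \eqref{pde}, equal to the same constant for $x$ outside a disc. If $u\leq v$ at $t=0$, then $u\leq v$ everywhere.
\end{prop}
\begin{proof}
Otherwise $u-v-2\eta t$ is positive somewhere for some $\eta>0$. The function
\[
u(x,t)-v(y,s)-\alpha^{-1}\big(|x-y|^4+|t-s|^2\big)-\eta(t+s)
\]
attains a positive maximum, and for small $\alpha$ it does so at a point with $t,s>0$. There the time derivatives $a$ and $a'$ of the test functions for $u$ and $v$ satisfy $a-a'=2\eta$. If $x=y$, the definition gives $a\leq0\leq a'$, a contradiction.

If $x\neq y$, let $q\neq0$ be the common spatial gradient, and let $e\perp q$ be a unit vector. By \cite[Theorem 3.2]{CIL} there are a limiting superjet of $u$ and a limiting subjet of $v$, with these first derivatives, whose spatial Hessians satisfy $X\xi\cdot\xi-Y\xi'\cdot\xi'\leq C|\xi-\xi'|^2$ for all $\xi,\xi'$. Put $\kappa=Xe\cdot e/|q|$ and $\kappa'=Ye\cdot e/|q|$. Then
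\[
\kappa z^2-\kappa'\leq C'(z-1)^2\qquad\text{for all }z\in\R .
\]
Taking $z=1$ gives $\kappa\leq\kappa'$. If equality holds, taking $z$ near $1$ gives $\kappa=\kappa'=0$. In both cases $F(\kappa+)\leq F(\kappa'-)$. The viscosity inequalities extend to limiting jets, because $F(\cdot+)$ is upper semicontinuous. So $a\leq|q|F(\kappa+)\leq|q|F(\kappa'-)\leq a'$, again a contradiction.
\end{proof}

\subsection{Convergence of the scheme.}
The functions $u_k$ are bounded by $\sup|u_0|$. Let $\bar u$ and $\underline u$ be the upper and lower limits of $u_k(y)$ as $n\to\infty$ and $(y,k\tau)\to(x,t)$.

If $x$ lies outside a closed disc $B$, then $B^c-x$ contains a closed half-plane through $0$, so $\Psi(B^c-x)\geq K(0)/2$. By \eqref{vote}, all $u_k$ keep the constant value of $u_0$ outside the disc of the theorem.

Given $x_0$ and $\eta>0$, choose $b$ with $u_0\leq u_0(x_0)+\eta+b|\cdot-x_0|^2$. Iterating \eqref{quad} gives the same bound for $u_k$, with $C_0bk\tau$ added. Thus $\bar u(\cdot,0)\leq u_0$.

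We will show that $\bar u$ is a subsolution. Since \eqref{median} is invariant under $u\mapsto-u$, the function $\underline u$ is then a supersolution with $\underline u(\cdot,0)\geq u_0$. Proposition \ref{comparison} yields $\bar u=\underline u$, and with it existence, uniqueness and uniform convergence.

Let $\bar u-\phi$ have a local maximum, equal to $0$, at $(x_0,t_0)$ with $t_0>0$. We may assume that it is strict. We use the following standard fact. Suppose that $\bar u-\psi$ has a strict local maximum at $(x_0,t_0)$, that $\psi$ is continuous, and that $\psi_n\to\psi$ uniformly near this point. Then along a subsequence there are points $(x_n,k_n\tau)\to(x_0,t_0)$ at which $u_k(x)-\psi_n(x,k\tau)$ is within $\tau^2$ of its supremum over a fixed neighborhood. With $t_n=k_n\tau$, this gives
\begin{equation}\label{nearmax}
u_{k_n-1}(x_n+y)\leq u_{k_n}(x_n)+\psi_n(x_n+y,t_n-\tau)-\psi_n(x_n,t_n)+\tau^2
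\end{equation}
for $y$ in a fixed neighborhood of $0$.

Suppose first that $D\phi=0$ and $D^2\phi=0$ at $(x_0,t_0)$. For any $b>0$ we have $D^2\phi\leq2bI$ near this point. Then \eqref{nearmax} with $\psi_n=\phi$, and \eqref{quad}, give $\phi_t(x_0,t_0)\leq C_0b$. So $\phi_t\leq0$, as required.

From now on $D\phi\neq0$. Put $a=\phi_t/|D\phi|$ and $\kappa_0=\kappa[\phi]$, with all derivatives taken at $(x_0,t_0)$. We must show that $a\leq F(\kappa_0+)$.

\medskip\noindent\textbf{Step I. Reduction to circles.}
Let $\kappa_1>\kappa_0$ be nonzero, let $\pm$ be its sign, and let $r=1/|\kappa_1|$. Choose the origin so that $x_0=\pm rD\phi/|D\phi|$. Put
\[
\psi(x,t)=\pm(|x|-r)+\gamma(t),\qquad\gamma(t)=a(t-t_0)+M(t-t_0)^2 .
\]
Let $\Theta$ be an increasing homeomorphism of $\R$ with $\Theta(z)=\phi(x_0,t_0)+|D\phi|z+Mz^2$ near $0$. At $(x_0,t_0)$, the function $\Theta\circ\psi-\phi$ vanishes together with its space-time gradient. Its Hessian is a fixed quadratic form plus $2M(|D\phi|\,dt^2+d\psi^2)$. The fixed form is positive on the line $\{dt=d\psi=0\}$, because $\kappa_1>\kappa_0$. So the Hessian is positive definite for large $M$.

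The functions $\Theta^{-1}\circ u_k$ also satisfy \eqref{median}. Replacing $u_k$ by them, we may assume that $\bar u-\psi$ has a strict local maximum, equal to $0$, at $(x_0,t_0)$.

\medskip\noindent\textbf{Step II.} \emph{If $\kappa_1>0$, $c>0$ and $\rho(c)<r$, then $a\leq c$.}

Take $c'>c$, $r'\in(\rho(c),r)$, and $d_n$ from Proposition \ref{upper}. The functions $\psi_n=d_n(x)-(r-r')+\gamma(t)$ converge uniformly to $\psi$ near $(x_0,t_0)$. By \eqref{nearmax},
\[
u_{k_n-1}(x_n+y)\leq u_{k_n}(x_n)+(c'-a)\tau+o(\tau)
\]
for all $y$ in a fixed neighborhood of $0$ with $d_n(x_n+y)\leq d_n(x_n)+c'\tau$. By Proposition \ref{upper} and \eqref{tail}, the set of these $y$ has $\Psi>0$ for large $n$. Now \eqref{vote} gives $a\leq c'$.

\medskip\noindent\textbf{Step III.} \emph{If $\kappa_1<0$, $c>0$ and $\rho(c)>r$, then $a\leq-c$.}

Suppose that $a>-c$. Choose $\delta\in(0,t_0)$ so small that $r_1=r+c\delta<\rho(c)$, that $\gamma(t)+ct$ is strictly increasing on $[t_0-\delta,t_0]$, and that $\bar u\leq\psi$ on $\bar B_\delta(x_0)\times[t_0-\delta,t_0]$. Along a subsequence there are points $(x_n,k_n\tau)\to(x_0,t_0)$ with $u_{k_n}(x_n)\to0$. Let $E_k=\{u_k\geq u_{k_n}(x_n)\}$ and $j_n=\lceil(t_0-\delta)/\tau\rceil$. Let $A_n$ be the closure of the set of all points
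\[
z+b,\qquad\text{where }z\in E_k\cap\bar B_\delta(x_0),\quad|b|\leq c(k-j_n)\tau,\quad j_n\leq k\leq k_n .
\]
The point $x_1=(r_1/r)x_0$ satisfies $\dist(x_1,A_n)\to0$.

If $(z,b,t)$ is a limit of such triples $(z,b,k\tau)$ as $n\to\infty$, then $\bar u(z,t)\geq0$. Hence $|z|\leq r+\gamma(t)$, and
\[
|z+b|\leq r_1+\gamma(t)+c(t-t_0)\leq r_1 .
\]
Thus $A_n\subset\bar B_{r_1+o(1)}$. Moreover, $z+b=x_1$ forces equality throughout, and so $t=t_0$ and $z=x_0$. Consequently there is $\beta>0$ such that, for large $n$, $z+b\in B_\beta(x_1)$ implies $k>j_n$ and $|z-x_0|<\delta/2$.

For such a point, \eqref{median} gives $\Psi(E_{k-1}-z)\geq0$, and
\[
A_n+\bar B_{c\tau}-(z+b)\supset(E_{k-1}-z)\cap B_{\delta/2}.
\]
By \eqref{tail}, inequality \eqref{stable} holds at these points. It extends to all of $A_n\cap B_\beta(x_1)$, because $x\mapsto\Psi(A-x)$ is upper semicontinuous for closed $A$. Proposition \ref{lower} gives $r_1\geq\rho(c)$, a contradiction.

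\medskip\noindent\textbf{Step IV. Conclusion.}
Let $\max\{\kappa_0,0\}<\kappa_1<\kappa_2$ and $c>F(\kappa_2)$. Then $\rho(c)\leq1/\kappa_2<1/\kappa_1$, so $a\leq c$ by Step II. This proves $a\leq F(\kappa_0+)$ whenever $F(\kappa_0+)\geq0$.

If $F(\kappa_0+)<0$, take $\kappa_1\in(\kappa_0,0)$ close to $\kappa_0$, and $0<c<F(|\kappa_1|)$. Then $\rho(c)>1/|\kappa_1|$, so $a\leq-c$ by Step III. Hence $a\leq F(\kappa_1)$, and we let $\kappa_1\downarrow\kappa_0$. Theorem \ref{T1} is proved.\qed

\section{The velocity function: proofs of Theorems \ref{T2} and \ref{T3}}

Oddness and monotonicity follow from \eqref{law}, and the linear bound from Lemma \ref{minimal}. The map $(y_1,y_2)\mapsto(y_1,\lambda y_2)$ carries $\mu_1$ to $\mu_\lambda$. It turns a $(c,S)$-profile $v$ into the $(\lambda c,\lambda S)$-profile $\lambda v$, of the same width. Thus $\rho_\lambda(\lambda c)=\rho_1(c)/\lambda$, which proves Theorem \ref{T2}(i).

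\subsection{The limiting case of large curvature.}
By \eqref{law}, part (ii) follows if $c\rho_1(c)\to m$ as $c\to\infty$. Since $c\rho_1(c)=\rho_{1/c}(1)$, we have to show that $\rho_\lambda(1)\to m$ as $\lambda\to0$.

Suppose that the covering radius of $\Lambda_j$ tends to $0$, and that $w_j\to w$ locally uniformly with a common quadratic bound. Riemann sums over the Voronoi cells give
\begin{equation}\label{riemann}
\operatorname{covol}(\Lambda_j)\,\Phi_{\Lambda_j}(w_j)\to\int_{\R^2}g(y_1)s_{\epi w}(y)\,dy=-\int_\R g\,w\,dt .
\end{equation}

\noindent\textbf{Upper bound.} Fix $0<\kappa<1/m$. By \eqref{riemann} there is $\beta>0$ such that $\Phi_\Lambda(pt+\kappa t^2/2-1)\geq0$ for all $|p|\leq1$ and all $\Lambda$ of covering radius at most $\beta$. Given $\Lambda$, let $Y$ be the set of $p$ for which $\Lambda^p$ has covering radius larger than $\beta$. Let $R=R(\max\{1,\kappa\})$. Let $v$ be the convex $C^1$ function whose slope $p$ runs through $[-S,S]$ according to
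\[
\frac{dx}{dp}=\frac1\kappa+R^2\one_Y(p).
\]
At a point $x$ with slope $p$ we have $v(x+t)-v(x)-pt\leq\kappa t^2/2$. If $[p-1,p+1]\not\subset Y$, then \eqref{profile} with $c=1$ follows by a shear. Otherwise
\[
v(x+t)-v(x)-pt\leq\frac{t^2}{2R^2}\leq\frac12\qquad\text{for }|t|\leq R,
\]
and \eqref{profile} follows from Lemma \ref{uniform} with $N=|y_1|$ and $l=2(y_2-py_1)$. So $\ell_{1,S}\leq2S/\kappa+R^2|Y\cap[-S,S]|$. As shears preserve $\mu_\lambda$,
\[
\rho_\lambda(1)\leq1/\kappa+R^2\mu_\lambda\{\text{covering radius}>\beta\}.
\]
The last term tends to $0$ with $\lambda$, because $\mu_\lambda$ is the image of $\mu_1$ under $\Lambda\mapsto\sqrt\lambda\,\Lambda$. Hence $\limsup\rho_\lambda(1)\leq m$.

\medskip\noindent\textbf{Lower bound.} Fix $S\geq1$ and a lattice $\Lambda$ of covolume one. Let $\ell=\liminf_{\lambda\to0}\ell_{1,S}(\sqrt\lambda\,\Lambda)$ and $\bar g=g/\int g$. By \eqref{riemann}, a subsequence of the smallest profiles converges to an $S$-Lipschitz function $v$ with $\bar g*v-v\leq1$. It equals $S|x|$ outside an interval $J\ni0$ of length $\ell$. Since $v-S|x|$ has compact support,
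\[
\int(\bar g*v-v)\,dx=S\int t^2\bar g\,dt=2mS .
\]
At distance $d$ from $J$ we have $\bar g*v-v\leq2S\int_{|t|>d}|t|\bar g\,dt\leq CSe^{-d}$. Using this for $d\geq\log S$ gives $2mS\leq\ell+2\log S+C$. By Fatou's lemma,
\[
\liminf_{\lambda\to0}\rho_\lambda(1)\geq m-\frac{2\log S+C}{2S}.
\]
Letting $S\to\infty$ completes the proof of (ii).

\subsection{Pinning for the heat kernel.}
By Lemma \ref{minimal} and monotone convergence, $\rho_1(c)\uparrow\rho_1(0)$ as $c\downarrow0$. So $F_1(\kappa)=0$ if and only if $|\kappa|\leq\kappa_*:=1/\rho_1(0)$. By the previous subsection $\rho_1(0)>0$. It remains to show that $\rho_1(0)<\infty$.

In Case (G), factor $g=g_1g_2$ with
\[
g_1(t)=4\sqrt{2\pi}\,e^{-t^2/8},\qquad g_2(t)=\frac{e^{-t^2/8}}{4\sqrt{2\pi}},\qquad\text{so that }\int_0^\infty g_2\,dt=\tfrac14 .
\]
Consider the finite measure on $(-S,S)$ which puts the mass $g_1(y_1)$ at $y_2/y_1$, for each $y\in\Lambda$ with $|y_2|<Sy_1$. Let $v$ be the convex function whose derivative is the quantile function of this measure, extended by $-S$ on the left and by $S$ on the right. For $|p|<S$, the edge of $v$ with slope $p$ has horizontal length equal to the mass at $p$.

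Fix $x$. Let $Y$ be the set of $y\in\Lambda$ with $y_1>0$ which give a negative term in \eqref{profile} with $c=0$. Vectors with $y_1=0$ give no negative term. For $y\in Y$ and $p=y_2/y_1$, the convex function $v(t)-pt$ is larger at both points $x\pm y_1$ than at $x$. Hence $|p|<S$, and the whole edge of slope $p$ lies over $[x-y_1,x+y_1]$. It follows that
\[
\sum_{y\in Y,\ y_1\leq t}g_1(y_1)\leq2t\quad\text{for all }t>0,\qquad\text{and so}\qquad
\sum_{y\in Y}g(y_1)\leq\int_0^\infty2t\,(-g_2'(t))\,dt=\tfrac12 .
\]
The negative terms in \eqref{profile} add up to $-\sum_Yg(y_1)$, while $y=0$ contributes $\frac12$. So $v$ is a $(0,S)$-profile. By Siegel's formula its mean width is at most $2S\int_0^\infty tg_1\,dt$. Therefore $\rho_1(0)\leq16\sqrt{2\pi}$, which proves (iii) in Case (G).

\subsection{Pinning for the majority rule.}
Let $\Lambda$ be regular. Let $Y$ be the finite set of primitive vectors $y\in\Lambda$ with $0<y_1\leq1$ and $|y_2|<Sy_1$, and put $n_y=\lfloor1/y_1\rfloor$. We claim that in Case (M)
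\begin{equation}\label{exact}
\ell_{0,S}(\Lambda)=\sum_{y\in Y}n_yy_1 .
\end{equation}
The polygon with the edges $n_yy$ is the analogue of the grid parabola of Rote, R\"uber and Saghafian \cite{RRS}, in whose work the constant $2\zeta(3)/\pi^2$ also appears.

Let $Z$ be the Minkowski sum of the sets $\{0,y,\dots,n_yy\}$, $y\in Y$. Let $V=\{z_2\geq S|z_1|\}$, and define $v$ by $\epi v=Z+V$. Then $v$ has slope $-S$ to the left, and slope $S$ to the right, of an interval of length $\sum n_yy_1$. At a point $a+b$ of its graph, with $a\in Z$ and $b\in V$, the set $A=\epi v-(a+b)$ contains $(Z-a)\cup V$. For each $y\in Y$, at least $n_y$ of the $2n_y$ points $jy$, $0<|j|\leq n_y$, lie in $Z-a$. These points therefore make a nonnegative total contribution to \eqref{profile}. All other lattice points with $|z_1|\leq1$ lie in $\pm V$, where $s_A\geq0$. So a translate of $v$ is a $(0,S)$-profile, and $\leq$ holds in \eqref{exact}.

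Conversely, let $v$ be a $(0,S)$-profile. Let $y\in Y$ and $p=y_2/y_1$, and let $x$ be the leftmost minimizer of $v(t)-pt$. The set $A=\epi(v(x+\cdot)-v(x))$ contains no pair $\pm z$ with $z\neq0$. So the only positive term in \eqref{profile} is the term $\frac12$ at the origin. A negative pair would contribute $-1$, so there is none. Since $-n_yy\notin A$, we get $n_yy\in A$, which says that $x+n_yy_1$ is also a minimizer. Minimizers lie in $[x_-,x_+]$ and are monotone in $p$. Hence the intervals $(x,x+n_yy_1)$, $y\in Y$, are disjoint subsets of $[x_-,x_+]$. This proves \eqref{exact}.

By Siegel's formula for primitive vectors,
\[
\rho_1(0)=\frac6{\pi^2}\int_0^1\Big\lfloor\frac1t\Big\rfloor t^2\,dt=\frac6{\pi^2}\sum_{j\geq1}\frac1{3j^3}=\frac{2\zeta(3)}{\pi^2}.
\]
This completes the proofs of Theorems \ref{T2} and \ref{T3}.\qed

\end{document}
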